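\documentclass[a4paper,10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\logit}{\operatorname{logit}}

\newtheorem{theo}{Theorem}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\title{Euler Limits for Lattice Gases without Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive nonlinear Euler equations from a deterministic and reversible microscopic dynamics. Given any lattice gas, in any dimension, we add a few bits to each site that decide when collisions take place. The result is a bijective cellular automaton on a finite torus, in which only the initial configuration is random. We show that it preserves local equilibrium, and follows the Euler equations of the gas, for as long as their solution is smooth. No ergodic hypothesis is assumed and no low-density limit is taken. The proof rests on a polarization theorem for stationary trajectories.
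\end{abstract}

\section{Introduction}

Lattice gas automata were introduced by Hardy, Pomeau and de Pazzis~\cite{HPP} as a minimal mechanical model of a fluid. Particles hop along a lattice and collide according to a local rule. On large scales, the conserved densities should obey a nonlinear hyperbolic system, the \emph{Euler equations} of the gas. The customary derivation~\cite{FHP,Frisch} assumes that the gas stays in local equilibrium.

Justifying this assumption for a deterministic system is an old open problem of statistical mechanics~\cite[Part I]{Spohn}. Rigorous work usually avoids it by adding noise. This is done for lattice gases in~\cite{DELP,EMY}, and for Hamiltonian particles by Olla, Varadhan and Yau~\cite{OVY}. The noise supplies the \emph{ergodic hypothesis}, which says that the relevant stationary states are mixtures of Gibbs states. Without noise, that hypothesis is left as an assumption, as in~\cite{NY}.

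Our question is whether the Euler limit can be proved for a \emph{bijective} local rule on a finite torus. Such a system receives no randomness after time zero, and its entropy never changes.

The known deterministic results are of a different kind. Hard rods~\cite{BDS} and the box-ball system~\cite{CS} are integrable, and their limits follow infinitely many conserved densities. For the disordered harmonic chain~\cite{BHO}, the dynamics is linear. Deng, Hani and Ma~\cite{DHM} reach the Euler equations from hard spheres by way of Boltzmann's equation, so the volume fraction of their gas tends to zero. For deterministic lattice dynamics, approach to equilibrium is known for algebraic rules without conservation laws~\cite{HST,Kapustin}. See~\cite{Taati} for a survey, and for numerical evidence when a conservation law is present.

We show that every lattice gas has a deterministic and reversible implementation for which the Euler limit holds. Each site carries finitely many extra bits. These move and interact by a fixed local rule, and they switch the collisions on and off. To our knowledge, this is the first unconditional derivation of a closed nonlinear system for mass, momentum and energy from a reversible deterministic dynamics at fixed density. Driving collisions with an auxiliary automaton is a familiar device in simulation~\cite{TM}. The obstacle to a proof is that the auxiliary bits get reused. On a torus of side $N$ in dimension $d$, order $N^d$ bits must decide order $N^{d+1}$ collisions, and the gas remembers them.

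We handle this memory with the idea that \c Sa\c so\u glu and Tal~\cite{ST} used to extend Ar\i kan's polarization~\cite{Arikan} to dependent processes. In their proof, the chain rule spreads a small amount of dependence over many indices, which makes the inputs of an XOR nearly independent given the side information. A monotone conditional entropy can then stop changing only at its extreme values. Stationarity and mixing prevent the two extremes from staying synchronized. We apply this scheme to the auxiliary bits, with a half-space of the automaton as side information.

Two further debts should be recorded. The passage from stationary states to the Euler equations is Yau's relative entropy method~\cite{Yau,OVY}. Transporting conditional laws along a direction in space-time, and exploiting their product structure, is a technique from measure rigidity. See~\cite{EK} for homogeneous spaces and~\cite{Pivato} for cellular automata.

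\section{Setting}
\label{sec:setting}

Fix a dimension $d\ge1$ and a finite set of velocities $V\subset\ZZ^d$. The gas at one site is described by $\eta\in\{0,1\}^V$, where $\eta_v=1$ if a particle of velocity $v$ is present. Fix also a set $\Pi$ of permutations of $\{0,1\}^V$, called \emph{collisions}. The space of collision invariants is
\[
\Lambda=\{\varphi\in\mathbb{R}^V:\ \varphi\cdot\pi(\eta)=\varphi\cdot\eta\ \text{ for all }\pi\in\Pi\text{ and all }\eta\}\;.
\]
For $f\in[0,1]^V$, let $\Ber(f)$ be the law under which the $\eta_v$ are independent with means $f_v$. We call $f$ an \emph{equilibrium} if every collision preserves $\Ber(f)$. Put $(\logit f)_v=\log\frac{f_v}{1-f_v}$. For $f\in(0,1)^V$, the probability of $\eta$ is proportional to $\exp(\eta\cdot\logit f)$. Such an $f$ is therefore an equilibrium if and only if $\logit f\in\Lambda$.

Let $\TT^d$ be the unit torus. A \emph{smooth solution} of the Euler equations is a $C^1$ function $p:\TT^d\times[0,T]\to(0,1)^V$, all of whose values are equilibria, such that
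\begin{equation}
\label{eq:euler}
\partial_\tau\sum_v\varphi_v\,p_v+\nabla\cdot\sum_v v\,\varphi_v\,p_v=0\qquad\text{for all }\varphi\in\Lambda\;.
\end{equation}
This is a symmetric hyperbolic system of $\dim\Lambda$ equations for the unknown $\logit p\in\Lambda$.

We now define the automaton. Choose an integer $M\ge2$ for which
\[
\ell(x)=x_1+Mx_2+\dots+M^{d-1}x_d
\]
is injective on $V$. Let $e_1,\dotsc,e_d$ be the unit vectors, and set
\[
w_0=-Ke_d\;,\qquad w_m=w_0+e_m\quad(1\le m\le d)\;,\qquad w_*=Ke_d\;.
\]
The integer $K$ is taken large enough that
\begin{equation}
\label{eq:speeds}
\ell(w_0)<\ell(w_1)<\dots<\ell(w_d)<\ell(v)<\ell(w_*)\qquad\text{for all }v\in V\;.
\end{equation}

The state of a site is $Z=(\eta,c,a)$. Here $c=(c_0,\dotsc,c_d)$ consists of $d+1$ bits, called \emph{coins}, and the \emph{instruction} $a$ belongs to a finite set $A$. Each element of $A$ is labelled by an operation of one of four kinds:
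\begin{enumerate}
\item do nothing;
\item for a given $m\in\{1,\dotsc,d\}$, replace $c_m$ by $c_m+c_{m-1}$ modulo $2$;
\item for a given $\pi\in\Pi$, replace $\eta$ by $\pi(\eta)$ if $c_d=1$;
\item for a given $\pi\in\Pi$, replace $\eta$ by $\pi(\eta)$.
\end{enumerate}
We require every operation of the first three kinds to occur as a label. The fourth kind is optional, and labels may repeat.

One time step has two stages. First, every site performs the operation named by its instruction. Then every $\eta_v$ moves by $v$, every $c_m$ moves by $w_m$, and every instruction moves by $w_*$. Both stages are bijections, so this is a reversible cellular automaton, on $\ZZ^d$ or on $(\ZZ/N\ZZ)^d$. We write $Z(x,t)$ for the state of site $x$ at time $t\in\ZZ$, before the first stage.

By (\ref{eq:speeds}), an instruction outruns everything it has influenced. The following definition records this property. A random trajectory on $\ZZ^d$ is \emph{stationary} if its law is invariant under all translations of space and time.

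\begin{defi}[Fresh trajectories]
A stationary trajectory is \emph{fresh} if the instructions $a(x,0)$ with $\ell(x)\le0$ are i.i.d.\ uniform on $A$, and are jointly independent of the family consisting of
\[
\eta(x,0),\,c(x,0)\quad\text{for }\ell(x)\ge0\;,\qquad\text{and}\qquad a(x,0)\quad\text{for }\ell(x)>0\;.
\]
\end{defi}

An instruction in a fresh trajectory may still be correlated with the gas behind it. Our side information will be the half-space
\[
\cF=\sigma\big(Z(x,0):\ \ell(x)>0\big)\;.
\]
Finally, $\gamma_f$ denotes the product of $\Ber(f)$ with the uniform laws on the coins and on $A$. Logarithms are natural, and $D(\cdot\|\cdot)$ is relative entropy.

\section{Main Results}

The two theorems below hold for every choice of $d$, $V$, $\Pi$ and $A$ allowed in Section~\ref{sec:setting}.

\begin{theo}[Polarization]
\label{thm:polar}
Let $Z$ be a fresh stationary trajectory. Almost surely, the conditional law of $Z(0,0)$ given $\cF$ has at least one of the following properties:
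\begin{enumerate}
\item[(i)] the coin $c_0$ is constant;
\item[(ii)] the law of $\eta$ is $\Ber(f)$ for some equilibrium $f$.
\end{enumerate}
\end{theo}

\begin{theo}[Euler limit]
\label{thm:euler}
Let $p$ be a smooth solution of (\ref{eq:euler}) on $\TT^d\times[0,T]$. Run the automaton on $(\ZZ/N\ZZ)^d$ from a random configuration, and let
\[
D_t=D\Big(\text{law of }Z(\cdot,t)\ \Big\|\ \bigotimes_x\gamma_{p(x/N,\,t/N)}\Big)\;.
\]
If $D_0=o(N^d)$ as $N\to\infty$, then
\begin{equation}
\label{eq:main}
\max_{0\le t\le NT}D_t=o(N^d)\;.
\end{equation}
In particular, for all $\tau\in[0,T]$, all $v\in V$ and all continuous $J:\TT^d\to\mathbb{R}$,
\begin{equation}
\label{eq:lln}
\frac1{N^d}\sum_xJ(x/N)\,\eta_v(x,\lfloor N\tau\rfloor)\longrightarrow\int_{\TT^d}J(\xi)\,p_v(\xi,\tau)\,d\xi\qquad\text{in probability.}
\end{equation}
\end{theo}

As a first example, take $V=\{-1,0,1\}^3$, and let $\Pi$ consist of all transpositions that preserve mass, momentum and kinetic energy. Then\footnote{Binary collisions that exchange one coordinate force each $\varphi\in\Lambda$ to be a sum of functions of single coordinates. The collisions $\{e_i,-e_i\}\leftrightarrow\{e_j,-e_j\}$ make the three quadratic coefficients equal.} $\Lambda$ is spanned by $1$, $v_1$, $v_2$, $v_3$ and $|v|^2$. Thus (\ref{eq:euler}) is a closed nonlinear system for these five densities in three dimensions.

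As a second example, take the gas of~\cite{HPP}. Here $V=\{\pm e_1,\pm e_2\}$, and the only collision rotates an isolated head-on pair. Three coins and four instructions suffice, for a total of nine bits per site. Adding many instructions of the fourth kind makes the fraction of instructions that do not force the collision as small as we wish. Our proof does not allow that fraction to be zero, so the following classical expectation remains open.

\begin{conj}[No auxiliary bits]
The analog of Theorem~\ref{thm:euler} holds for the original automaton of~\cite{HPP}, in which every isolated head-on pair collides.
\end{conj}

We also make no claim about Newtonian particles, or about times after a shock has formed.

Alternative (i) cannot be removed from Theorem~\ref{thm:polar}. Suppose that $A$ has no instruction of the fourth kind, and set all coins to $0$. No collision ever occurs, and an i.i.d.\ gas with \emph{any} densities $f$ gives a fresh stationary trajectory. The ergodic hypothesis is thus false in general. What replaces it is that every failure of equilibrium is paid for with a whole bit of relative entropy.

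\section{Notation}

A \emph{channel} is one of the $d+1$ coins or one of the $|V|$ particle velocities. The instruction is not a channel. If a channel moves with velocity $w$, its \emph{speed} is the signed integer $\ell(w)$. Speeds are distinct, and we order the channels by them. By (\ref{eq:speeds}), the slowest channels are $c_0,\dotsc,c_d$, in this order.

A \emph{ray} of a channel is a line $t\mapsto x+tw$, with $x\in\ZZ^d$ and $t$ real. It carries one bit, which can change only at integer times. A \emph{sheet} is the set of all rays of one channel with the same $\ell(x)$. Its \emph{position} at time $t$ is $\ell(x)+t\ell(w)$, and its \emph{value} is the family of its bits. We may therefore picture the automaton as a collection of sheets moving along a line. Let
\[
\cG(u,t)=\sigma\big(\text{all instructions, and the values at time $t$ of the sheets at positions}>u\big)\;.
\]
At an integer time, it does not matter whether values are read before or after the local operations, since these are bijections that act site by site.

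A \emph{meeting} is a point $(u,t)$ occupied by at least two sheets. Every point of $\ZZ^2$ is a meeting of all channels, and each sheet has finitely many meetings per unit of time. At a given meeting we write $\cG=\cG(u,t)$. The sheet of channel $k$, if present, has an input value $I_k$ and an output value $O_k$. The two are equal unless $t$ is an integer. The subscripts $<k$ and $>k$ refer to the slower and the faster sheets in the meeting. A superscript $F$ restricts a value to a finite set $F$ of rays.

Just before a meeting the slower sheets have the larger positions, and just after it the faster ones do. Hence, if $u(s)$ is the position of the sheet of channel $k$,
\begin{equation}
\label{eq:beforeafter}
\cG(u(s),s)=
\begin{cases}
\cG\vee\sigma(I_{<k}) & \text{for $s$ just before $t$}\;,\\
\cG\vee\sigma(O_{>k}) & \text{for $s$ just after $t$}\;.
\end{cases}
\end{equation}
Between two consecutive meetings of the sheet, $\cG(u(s),s)$ does not change.

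\section{Proof of Theorem~\ref{thm:polar}}

In this section $Z$ is a fresh stationary trajectory. We first show that the coins are conditionally independent, then that they polarize, and last that one undetermined coin puts the whole gas in equilibrium.

Call channel $k$ \emph{decoupled} if, at each of its meetings, $O_k$ and $O_{>k}$ are independent given $\cG$. The idea of the first lemma is simple. A sheet can only lose entropy when faster sheets join its side information. In a stationary trajectory it cannot go on losing, so those sheets must be useless for predicting it.

\begin{lemm}
\label{lem:monotone}
Suppose that all channels slower than $k$ are decoupled. Suppose also that
\begin{equation}
\label{eq:balanced}
H(O_k^F|O_{<k},\cG)=H(I_k^F|I_{<k},\cG)
\end{equation}
for all finite $F$, at all meetings with integer $t$. Then $k$ is decoupled.
\end{lemm}

\begin{IEEEproof}
At the other meetings (\ref{eq:balanced}) holds trivially. Fix a sheet of channel $k$ and a finite set $F$ of its rays. At a time $s$ between meetings, let $\phi(s)$ be the conditional entropy of the bits on $F$ given $\cG(u(s),s)$.

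Consider a meeting at time $t$. The slower channels are decoupled, so $O_{<k}$ and $O_k$ are independent given $\cG$. Using (\ref{eq:beforeafter}), this independence, and (\ref{eq:balanced}), we get
\begin{equation}
\label{eq:chain}
\phi(t+)=H(O_k^F|O_{>k},\cG)\le H(O_k^F|\cG)=H(O_k^F|O_{<k},\cG)=H(I_k^F|I_{<k},\cG)=\phi(t-)\;.
\end{equation}
Thus $\phi$ is nonincreasing. If $w$ is the velocity of the channel, translation by $(w,1)$ maps each of its rays to itself. By stationarity, $\phi$ has period $1$, and so it is constant. The inequality in (\ref{eq:chain}) is therefore an equality. That is, $O_k^F$ and $O_{>k}$ are independent given $\cG$. Since $F$ was arbitrary, the lemma follows.
\end{IEEEproof}

\begin{coro}
\label{cor:coins}
All coins are decoupled.
\end{coro}

\begin{IEEEproof}
Let $k$ be a coin. Given the instructions, $I_{<k}$ and $O_{<k}$ determine each other. Given these as well, $I_k^F$ and $O_k^F$ determine each other. Hence (\ref{eq:balanced}) holds, and we apply Lemma~\ref{lem:monotone} to $c_0,\dotsc,c_d$ in turn.
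\end{IEEEproof}

Freshness enters next. The outputs are independent for the instructions that actually arrive. The inputs cannot anticipate these instructions, so the outputs would have been independent for any others too.

Let $\mu$ be the conditional law of the inputs at the meeting $(0,0)$ given $\cG(0,0)$. It is a random law on the variables $\eta(x),c(x)$ with $\ell(x)=0$. The sigma-field $\cG(0,0)$ is generated by $\cF$ and the instructions $a(x,0)$ with $\ell(x)\le0$. By freshness, $\mu$ is also the conditional law of the inputs given $\cF$.

\begin{lemm}
\label{lem:xor}
Almost surely, the following hold under $\mu$ for all finite $F\subset\{\ell=0\}$ and all $x\in F$.
\begin{enumerate}
\item[(a)] The blocks $c_0(F),\dotsc,c_d(F),\eta(F)$ are independent.
\item[(b)] For $1\le m\le d$, either $c_{m-1}(x)$ is constant or $c_m(x)$ is uniform.
\item[(c)] If $c_d(x)$ is not constant, then applying any $\pi\in\Pi$ at $x$ preserves the law of $\eta(F)$.
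\end{enumerate}
\end{lemm}

\begin{IEEEproof}
For $\alpha\in A^F$, let $\mu^\alpha$ be the law obtained from the marginal of $\mu$ on $F$ by performing the instructions $\alpha$. The conditional law of the outputs on $F$ given $\cG(0,0)$ is $\mu^\alpha$ with $\alpha=a(F,0)$. By Corollary~\ref{cor:coins}, it almost surely makes the $d+2$ blocks independent. Now $\mu$ is $\cF$-measurable, while $a(F,0)$ is uniform and independent of $\cF$. Consequently, almost surely, the blocks are independent under $\mu^\alpha$ for \emph{every} $\alpha\in A^F$.

Choosing $\alpha$ to do nothing gives (a). For the rest, let $U$ be a bit, let $Y$ be independent of $U$, and let $\pi$ permute the alphabet of $Y$. The conditional laws of $\pi^U(Y)$ given $U=0$ and $U=1$ are the laws of $Y$ and of $\pi(Y)$. Hence, if $\pi^U(Y)$ is independent of $U$, then either $U$ is constant or $\pi$ preserves the law of $Y$.

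For (b), let $\alpha$ add $c_{m-1}$ to $c_m$ at $x$ and do nothing elsewhere. Take $U=c_{m-1}(x)$ and $Y=c_m(x)$, and let $\pi$ flip the bit. For (c), let $\alpha$ be an instruction of the third kind at $x$ and do nothing elsewhere. Take $U=c_d(x)$ and $Y=\eta(F)$.
\end{IEEEproof}

By stationarity, Lemma~\ref{lem:xor} holds at every meeting with integer $t$. Part (c) is what we want, but it says nothing at sites where $c_d$ is determined by the side information. We must exclude a mixture of determined and undetermined sites, much as~\cite{ST} must exclude synchronized erasures. This is the reason for having $d+1$ coins.

Let $h_m(x,t)$ be the entropy of the conditional law of $c_m(x,t)$ given $\cG(\ell(x),t)$. We stress that this is a random variable, with values in $[0,\log2]$.

\begin{lemm}
\label{lem:transport}
Almost surely, $h_m(x+w_m,t+1)=h_m(x,t)$ for all $m$, $x$ and $t$.
\end{lemm}

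\begin{IEEEproof}
Follow the ray of $c_m$ through $(x,t)$. Let $q(s)$ be the conditional law of its bit given $\cG(u(s),s)$. This law does not change between meetings.

At a meeting, the coin inputs are independent given $\cG$. This is Lemma~\ref{lem:xor}(a) at integer times, and Corollary~\ref{cor:coins} at other times. By (\ref{eq:beforeafter}), just before the meeting $q$ is the conditional law of the input bit given $\cG$. Since $c_m$ is decoupled, just after the meeting $q$ is the conditional law of the output bit given $\cG$.

These two bits are equal unless the instruction adds $c_{m-1}$ to $c_m$, which is a $\cG$-measurable event. On that event, Lemma~\ref{lem:xor}(a) and (b) show that we are either adding a constant, or adding an independent bit to a uniform one. Neither changes the entropy. The entropy of $q$ is thus constant along the ray, and it equals $h_m$ at each integer point of the ray.
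\end{IEEEproof}

Let $G$ be the event that $h_0(z)>0$ for some $z\in\ZZ^{d+1}$.

\begin{coro}
\label{cor:spread}
Almost surely on $G$, we have $h_d(z)=\log2$ for all $z\in\ZZ^{d+1}$.
\end{coro}

\begin{IEEEproof}
Suppose that $h_0(z)>0$. Applying Lemma~\ref{lem:transport} and Lemma~\ref{lem:xor}(b) alternately gives
\[
h_m\Big(z+\sum_{j=0}^m n_j\,(w_j,1)\Big)=\log2
\]
for $1\le m\le d$ and all integers $n_0,\dotsc,n_m$. Since $w_j-w_0=e_j$, the vectors $(w_0,1),\dotsc,(w_d,1)$ generate $\ZZ^{d+1}$.
\end{IEEEproof}

On $G$, then, collisions leave the conditional law of the gas unchanged. This lets us continue the induction of Lemma~\ref{lem:monotone} through the particle channels.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:polar}]
Outside $G$ we have $h_0(0,0)=0$, which is alternative (i). Suppose that $\Pr(G)>0$.

The event $G$ is invariant under translations. The trajectory is determined by its configuration at any one integer time, so $G$ can be approximated by events that involve finitely many sites at that time. By invariance, these sites may be moved to where $\ell$ is as large as we like. Hence, up to null sets, $G$ belongs to $\cF$ and to every $\cG(u,t)$. Conditioning on $G$ therefore preserves stationarity, freshness, and all the conditional laws above. We may assume that $\Pr(G)=1$.

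Consider a meeting with integer $t$, and condition on $\cG$. By Corollary~\ref{cor:spread} and Lemma~\ref{lem:xor}(c), the law of the particle inputs on a finite set of sites is preserved by every collision at every one of those sites. The collisions actually performed are chosen by the instructions, which are known, and by the coins, which are independent of the particles by Lemma~\ref{lem:xor}(a). Thus the particle outputs have the same conditional law as the particle inputs.

Let $k$ be a particle channel. The coins can be dropped from the conditioning on both sides of (\ref{eq:balanced}), by Corollary~\ref{cor:coins} on the left and by Lemma~\ref{lem:xor}(a) on the right. The two sides are then equal by the previous paragraph. Applying Lemma~\ref{lem:monotone} in order of increasing speed, we find that all particle channels are decoupled.

The outputs of the particle channels are therefore independent given $\cG$, and so are the inputs, which have the same law. In particular, the law of $\eta(0)$ under $\mu$ is $\Ber(f)$ for some $f$. Every collision preserves this law, so $f$ is an equilibrium. This is alternative (ii).
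\end{IEEEproof}

\section{Proof of Theorem~\ref{thm:euler}}

As in~\cite{Yau,OVY}, we aim at a Gronwall inequality for the relative entropy. Write
\[
\theta=\logit p\;,\qquad g_v=\partial_\tau\theta_v+v\cdot\nabla\theta_v\;.
\]
The letter $C$ denotes constants that depend only on the automaton and on the solution $p$. The next two lemmas are the standard computations of the method, and we prove them in the appendix.

\begin{lemm}
\label{lem:balance}
Uniformly for $0\le t\le NT-1$,
\[
D_{t+1}-D_t=-\frac1N\sum_x\sum_v g_v\Big(\frac xN,\frac tN\Big)\Big[E\,\eta_v(x+v,t+1)-p_v\Big(\frac xN,\frac tN\Big)\Big]+o(N^{d-1})\;.
\]
\end{lemm}

\begin{lemm}
\label{lem:quadratic}
At every point of $\TT^d\times[0,T]$, and for every equilibrium $f$, we have $|g\cdot(f-p)|\le C|f-p|^2$.
\end{lemm}

Pinsker's inequality alone bounds $g\cdot(E\eta-p)$ by the square root of a relative entropy, which is too weak for Gronwall's lemma. Polarization removes the square root. For a stationary trajectory $Z$ and $f\in(0,1)^V$, define
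\[
\kappa(Z,f)=E\,D\big(\text{law of $Z(0,0)$ given $\cF$}\ \big\|\ \gamma_f\big)=-H\big(Z(0,0)\big|\cF\big)-E\log\gamma_f\big(Z(0,0)\big)\;.
\]

\begin{coro}
\label{cor:linear}
Let $Z$ be a fresh stationary trajectory. At every point of $\TT^d\times[0,T]$,
\[
\big|g\cdot\big(E\,\eta(0,0)-p\big)\big|\le C\,\kappa(Z,p)\;.
\]
\end{coro}

\begin{IEEEproof}
Let $f=E[\eta(0,0)|\cF]$, and let $\Delta$ be the random relative entropy whose mean is $\kappa(Z,p)$. It is enough to show that $|g\cdot(f-p)|\le C\Delta$ almost surely. We use Theorem~\ref{thm:polar}, and the fact that taking a marginal cannot increase relative entropy.

In case (i), the marginal of $c_0$ gives $\Delta\ge\log2$, while $|g\cdot(f-p)|$ is bounded. In case (ii), the marginal of $\eta$ and Pinsker's inequality, applied to each velocity, give
\[
\Delta\ge D\big(\Ber(f)\,\|\,\Ber(p)\big)\ge2|f-p|^2\;,
\]
and Lemma~\ref{lem:quadratic} applies.
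\end{IEEEproof}

We now extract stationary trajectories from the finite system. Extend its trajectory periodically to $\ZZ^d$, and by reversibility to all $t\in\ZZ$. Let $Q\subset\TT^d\times[0,T]$ be a box of volume $|Q|>0$. Choose $(x,t)$ uniformly among the lattice points with $(x/N,t/N)\in Q$, and move the origin to $(x,t)$. By compactness, the resulting laws converge along a subsequence. We denote any such limit by $Z^Q$. It is a trajectory of the automaton. It is stationary, because a fixed translation changes a vanishing fraction of the possible origins.

Freshness needs an argument, since instructions wind around the torus and revisit gas that they have already affected. The next lemma shows that a small relative entropy at one time guarantees freshness for a fixed macroscopic time afterwards. Let $L$ be the largest sup-norm of a vector in $V\cup\{w_0,\dotsc,w_d,w_*\}$, and put $\tau_*=1/(10L)$.

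\begin{lemm}
\label{lem:fresh}
Let $t_0=\lfloor N\tau_0\rfloor$, and suppose that $D_{t_0}=o(N^d)$ along the subsequence that defines $Z^Q$. If $Q\subset\TT^d\times[\tau_0,\tau_0+\tau_*]$, then $Z^Q$ is fresh.
\end{lemm}

\begin{IEEEproof}
Order $\ZZ^d$ by the value of $\ell$, breaking ties lexicographically. This total order $\succ$ is invariant under translations. Let $\Gamma=\{y\succ0:\ \|y\|_\infty\le N/4\}$. Let $X$ denote all particles and coins at time $t_0$, and define
\[
\delta(x)=\log|A|-H\big(a(x,t_0)\,\big|\,X,\ a(x+\Gamma,t_0)\big)\ge0\;.
\]

We first show that $\delta$ is small on average. Let $S\subset\ZZ^d$ be a cube of side $N$. By the chain rules for relative entropy and for entropy,
\[
D_{t_0}\ge N^d\log|A|-H\big(a(S,t_0)\,\big|\,X\big)=\sum_{x\in S}\Big[\log|A|-H\big(a(x,t_0)\,\big|\,X,\ (a(y,t_0))_{y\in S,\,y\succ x}\big)\Big]\;.
\]
Each term is nonnegative, and it is at least $\delta(x)$ when $x+\Gamma\subset S$. For large $N$, the sites with this property include a cube of side at least $N/3$. Using $3^d$ translates of $S$, we obtain
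\begin{equation}
\label{eq:delta}
\sum_x\delta(x)\le3^dD_{t_0}=o(N^d)\;.
\end{equation}

Next, fix finite sets $B\subset\{\ell\ge0\}$ and $B'\subset\{y\succ0\}$. Let $Y(x,t)$ consist of the particles and coins on $x+B$ and the instructions on $x+B'$, at time $t$. For $(x/N,t/N)\in Q$, put $r=t-t_0$ and $x'=x-rw_*$. Then $0\le r\le\tau_*N+1$, and $a(x+y,t)=a(x'+y,t_0)$ for all $y$.

Trace the dynamics backwards from $(x+y,t)$, where $y\in B$. The particles and coins there are a function of $X$ and of instructions of the form $a(x+y-s,t-j)$. Here $1\le j\le r$, and $s$ is a sum of $j$ velocities of channels. Such an instruction equals $a(x'+y',t_0)$, where $y'=y+jw_*-s$. By (\ref{eq:speeds}) we have $\ell(y')>0$. For large $N$ we also have $\|y'\|_\infty\le\|y\|_\infty+2Lr\le N/4$. Hence $Y(x,t)$ is a function of $X$ and $a(x'+\Gamma,t_0)$, and
\[
\log|A|-H\big(a(x,t)\,\big|\,Y(x,t)\big)\le\delta(x')\;.
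\]

By (\ref{eq:delta}), the average of the right side over the lattice points of $Q$ tends to zero. Conditional entropy on finite alphabets is concave and continuous in the joint law. Thus, in $Z^Q$, the instruction $a(0,0)$ is uniform and independent of $Y(0,0)$. The sets $B$ and $B'$ were arbitrary. By stationarity, each $a(x,0)$ is therefore uniform given the instructions at all $y\succ x$ together with the particles and coins on $\{\ell\ge\ell(x)\}$. Applying this to the sites of a finite subset of $\{\ell\le0\}$, one at a time, proves freshness.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:euler}]
Let $R_N(\tau)=N^{-d}D_{\lfloor N\tau\rfloor}$. Lemma~\ref{lem:balance} gives $|D_{t+1}-D_t|\le CN^{d-1}$. By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence along which $R_N$ converges uniformly to a continuous $R\ge0$ with $R(0)=0$. To prove (\ref{eq:main}) we must show that $R\equiv0$. Since $\tau_*$ is fixed, it suffices to show that $R(\tau_0)=0$ implies $R(\tau_1)=0$ whenever $\tau_0<\tau_1\le\min\{\tau_0+\tau_*,T\}$.

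Divide $\TT^d\times[\tau_0,\tau_1]$ into $n^{d+1}$ equal boxes $Q$, and pass to a subsequence along which all the limits $Z^Q$ exist. They are fresh by Lemma~\ref{lem:fresh}. Let $p^Q$ and $g^Q$ be the values of $p$ and $g$ at the center of $Q$. Below, $\epsilon_n$ denotes errors caused by replacing $p$ and $g$ with these values. By uniform continuity, $\epsilon_n\to0$ as $n\to\infty$. Summing Lemma~\ref{lem:balance} over $t$, letting $N\to\infty$, and applying Corollary~\ref{cor:linear}, we get
\begin{equation}
\label{eq:step1}
R(\tau_1)\le\sum_Q|Q|\,\big|g^Q\cdot\big(E\,\eta^Q(0,0)-p^Q\big)\big|+\epsilon_n\le C\sum_Q|Q|\,\kappa(Z^Q,p^Q)+\epsilon_n\;.
\end{equation}

It remains to bound the last sum. Fix a finite $B\subset\{\ell>0\}$. Expand $H(Z(\cdot,t))$ by the chain rule, listing the sites of a cube of side $N$ in decreasing order. For all but $O(N^{d-1})$ sites $x$, the set $x+B$ is listed before $x$. Since conditioning reduces entropy,
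\[
\sum_x\Big[-H\big(Z(x,t)\,\big|\,Z(x+B,t)\big)-E\log\gamma_{p(x/N,\,t/N)}\big(Z(x,t)\big)\Big]\le D_t+O(N^{d-1})\;.
\]
Sum over $t$, divide by $N^{d+1}$, and let $N\to\infty$. Concavity and continuity of conditional entropy yield
\[
\sum_Q|Q|\Big[-H\big(Z^Q(0,0)\,\big|\,Z^Q(B,0)\big)-E\log\gamma_{p^Q}\big(Z^Q(0,0)\big)\Big]\le\int_{\tau_0}^{\tau_1}R(\tau)\,d\tau+\epsilon_n\;,
\]
where $\epsilon_n$ does not depend on $B$. As $B$ increases to $\{\ell>0\}$, each bracket tends to $\kappa(Z^Q,p^Q)$ by martingale convergence. Substituting in (\ref{eq:step1}) and letting $n\to\infty$ gives
\[
R(\tau_1)\le C\int_{\tau_0}^{\tau_1}R(\tau)\,d\tau\;.
\]
This holds for all $\tau_1$ in the stated range, so $R$ vanishes there by Gronwall's lemma. We have proved (\ref{eq:main}).

For (\ref{eq:lln}), fix $\epsilon>0$, and let $\mathcal{E}$ be the event that its two sides differ by more than $\epsilon$. Under the product law in the definition of $D_{\lfloor N\tau\rfloor}$, Hoeffding's inequality bounds the probability of $\mathcal{E}$ by $e^{-bN^d}$, for some $b>0$ and all large $N$. Data processing for the indicator of $\mathcal{E}$ then gives
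\[
\Pr(\mathcal{E})\le\frac{D_{\lfloor N\tau\rfloor}+\log2}{bN^d}\;,
\]
which tends to zero by (\ref{eq:main}).
\end{IEEEproof}

\section{Appendix}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:balance}]
Abbreviate $\theta_v(x/N,t/N)$ to $\theta_v[x,t]$, and let $\Psi(s)=\log(1+e^s)$. Then
\[
D_t=-H\big(Z(\cdot,t)\big)+N^d\log\big(2^{d+1}|A|\big)+\sum_x\sum_v\Big(\Psi(\theta_v[x,t])-\theta_v[x,t]\,E\,\eta_v(x,t)\Big)\;.
\]
The automaton is a bijection, so the first term does not depend on $t$. Since $\theta[x,t]\in\Lambda$,
\[
\sum_v\theta_v[x,t]\,\eta_v(x,t)=\sum_v\theta_v[x,t]\,\eta_v(x+v,t+1)\;.
\]
Use this identity in $D_t$. In $D_{t+1}$, replace $x$ by $x+v$ in the terms with velocity $v$. Writing $s=\theta_v[x,t]$ and $s'=\theta_v[x+v,t+1]$, we obtain
\[
D_{t+1}-D_t=\sum_x\sum_v\Big(\Psi(s')-\Psi(s)-(s'-s)\,E\,\eta_v(x+v,t+1)\Big)\;.
\]
The function $\theta$ is $C^1$ on a compact set, so $s'-s=g_v(x/N,t/N)/N+o(1/N)$ uniformly. Moreover, $\Psi'(s)=p_v(x/N,t/N)$ and $\Psi''$ is bounded. Taylor's formula finishes the proof.
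\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:quadratic}]
By compactness, $g$ is bounded and $p$ takes values in $[2\epsilon,1-2\epsilon]^V$ for some $\epsilon>0$. If $|f-p|\ge\epsilon$, then $|g\cdot(f-p)|\le|g|\,|f-p|^2/\epsilon$, and we are done.

Otherwise $f\in[\epsilon,1-\epsilon]^V$. Both $f$ and $p$ are equilibria, so $\varphi=\logit f-\logit p$ belongs to $\Lambda$. By Taylor's formula,
\[
f_v-p_v=p_v(1-p_v)\,\varphi_v+O\big(|f-p|^2\big)\;,
\]
with a constant that depends only on $\epsilon$. Since $p_v(1-p_v)g_v=\partial_\tau p_v+v\cdot\nabla p_v$,
\[
g\cdot(f-p)=\sum_v\varphi_v\big(\partial_\tau p_v+v\cdot\nabla p_v\big)+O\big(|f-p|^2\big)\;.
\]
The sum vanishes by (\ref{eq:euler}), applied to the constant vector $\varphi$.
\end{IEEEproof}

\end{document}
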